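\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\title{An elementary proof of the Brownian\\ non-disconnection formula on an annulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
Cai, Fu, Sun and Xie computed the probability that a Brownian crossing of an annulus leaves the two boundary circles connected, using Schramm-Loewner evolution (SLE) and Liouville quantum gravity (LQG). We give a short proof that uses neither. We force the path to revisit the boundary at a given point, derive a parabolic equation for the mass of such non-disconnecting paths, and solve it by the maximum principle. The probability comes out as an infinite product. As a byproduct, we obtain a proof without SLE that the Brownian disconnection exponent is $1/4$.
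\end{abstract}

\section{Introduction}

A planar Brownian path that crosses a wide annulus is very likely to close a loop around the hole. The decay rate of the probability that it fails to do so is the disconnection exponent, whose computation was an early success of the Schramm-Loewner evolution (SLE). Let $B$ be a planar Brownian motion with $B_0=0$, and let $\S^1$ be the unit circle. Write $T_\tau$ for the time of the first visit to $e^{-2\pi\tau}\S^1$ and, for $\tau>0$, write $\sigma_\tau$ for the time of the last visit to this circle before $T_0$. Denote by $E_\tau$ (resp.\ $G_\tau$) the event that $e^{-2\pi\tau}\S^1$ and $\S^1$ can be joined by a path avoiding $B[T_\tau,T_0]$ (resp.\ $B[\sigma_\tau,T_0]$).

\begin{theorem}[Lawler-Schramm-Werner~\cite{LSW01}]\label{thm:lsw}
As $\tau\to\infty$, we have $\P[E_\tau]=(e^{-2\pi\tau})^{\frac14+o(1)}$.
\end{theorem}

For $G_\tau$ there is an exact formula. It involves the Dedekind eta function, given for $s>0$ by $\eta(is)=e^{-\pi s/12}\prod_{n\ge1}(1-e^{-2\pi ns})$.

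\begin{theorem}[Cai-Fu-Sun-Xie~\cite{CFSX}]\label{thm:main}
For every $\tau>0$,
\begin{equation}\label{eq:exact}
\P[G_\tau]=\frac{8\tau}{\sqrt3\,\eta(2i\tau)}\sum_{n=1}^\infty(-1)^{n-1}n\sin\Big(\frac{2\pi}{3}n\Big)\exp\Big(-\frac{2\pi}{3}n^2\tau\Big).
\end{equation}
\end{theorem}

The purpose of this paper is to give an elementary proof of Theorem~\ref{thm:main}. We establish it in the following form, which a classical $q$-series identity converts into~\eqref{eq:exact}.

\begin{theorem}\label{thm:product}
For every $\tau>0$,
\begin{equation}\label{eq:product}
\P[G_\tau]=\prod_{n=1}^\infty\tanh^2\Big(\frac{\pi n}{2\tau}\Big).
\end{equation}
\end{theorem}

Theorem~\ref{thm:lsw} is not used in the proof, and follows from it in a few lines. The product also shows that $G_\tau$ has the same probability as a much simpler event.

\begin{corollary}\label{cor:winding}
$\P[G_\tau]$ equals the probability that the continuous argument of $B$ stays within $2\pi$ of its value at time $\sigma_\tau$ throughout $[\sigma_\tau,T_0]$.
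\end{corollary}

The proof in~\cite{CFSX} replaces Brownian motion by radial SLE$_6$ and describes the latter by conformal welding of Liouville quantum gravity (LQG) surfaces. It then uses the integrability of Liouville conformal field theory on the annulus~\cite{Wu22,ARS}, and returns to Brownian motion through cut times and Werner's loop measure~\cite{Wer08}. Cardy's annulus formula for percolation~\cite{Car06} had been proved with LQG in~\cite{SXZ24}. Other routes to formulae of this kind have appeared recently. Miller and Werner~\cite{MW26} approach the integrability of conformal loop ensembles through SLE martingales, and Jin, Sun and Wu~\cite{JSW26} recover known annulus partition functions from the conformal field theory of SLE loops. Both routes are built on SLE. The point of the present proof is that it needs no SLE either. Its only probabilistic inputs are textbook properties of Brownian excursions and Fomin's identity for two random walks, which serves for one crude upper bound.

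\subsection{Proof strategy based on boundary visits}

Lift the path to a strip of height $\pi$, in which one turn around the annulus is a translation by $L=\pi/\tau$. Then $G_\tau$ says that the lift is disjoint from its translates. Let $A(L,x)$ be the mass of paths with this property that start at $0$, revisit the bottom of the strip at $x\in(0,L)$, and then cross to the top. As $x\to0$, the quantity $x^2A(L,x)$ tends to $\P[G_\tau]$.

The first step is to find an equation for $A$. Removing a small bump at a second boundary point $y$ changes $A$ by a first order differential operator, and the change is the mass of paths visiting both $x$ and $y$. This mass is symmetric in $x$ and $y$, up to an error $O(|x-y|^2)$. Letting $y\to x$ in the symmetry gives a third order equation, which turns out to be the $x$-derivative of a parabolic one. The second step is to solve the parabolic equation. Its unknown constant of integration cancels in $A(L,x)-A(L,L-x)$, and the maximum principle identifies this difference with an explicit function.

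The computation with a small bump is the Ward identity of Friedrich and Werner~\cite[Section~3]{FW03}, who derived it in the half-plane from conformal restriction~\cite{LSW03}. They also describe the boundary visits of a Brownian excursion by a sum over the order of the visits. We use a periodic version of their argument, with the vector field of the annulus Loewner equation~\cite{Zha04}. The idea of obtaining a differential equation from the commutation of two boundary deformations appears in Dub\'edat's work~\cite{Dub07}. In the language of~\cite{BPZ}, our third order equation is the level three degeneracy of a boundary field of weight $2$ at central charge $0$. No result from these papers is needed below.

\subsection{Outlook}
\begin{itemize}
\item We prove Corollary~\ref{cor:winding} by computing both sides. We do not know a transformation of paths that explains it.
\item The reduction to a parabolic equation uses that the starting point has conformal weight $1$. For several excursions from the same point the weight is larger, and a further idea seems necessary.
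\end{itemize}

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:pre} collects facts on excursions and restates the problem in a strip. The parabolic equation is derived in Section~\ref{sec:pde} and solved in Section~\ref{sec:max}, which proves Theorem~\ref{thm:product}. Section~\ref{sec:end} deduces the other statements above.

\section{Preliminaries}\label{sec:pre}

Let $S=\{z:0<\Im z<\pi\}$. Curves are taken modulo reparametrization, with the uniform distance, and we use the same letter for a curve and its trace. The symbol $\oplus$ denotes concatenation; for measures it denotes the image of the product measure under concatenation. Set
\[
\zeta_0(z)=\frac12\coth\frac z2,\qquad K(z)=-\zeta_0'(z)=\frac1{4\sinh^2(z/2)}.
\]
For $x>0$ we have $K(x)=\sum_{m\ge1}me^{-mx}$, and hence
\begin{equation}\label{eq:K}
K(x+a)\le e^{-a}K(x)\qquad\text{for } x>0,\ a\ge0.
\end{equation}

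\subsection{Brownian excursions in a strip}

A \emph{target} is either a point $v\in\R$ or the whole top line $\R+i\pi$, which we denote by $*$. The associated positive harmonic functions on $S$ are
\[
h_v(z)=-\Im\zeta_0(z-v)=\frac{\sin(\Im z)}{2\cosh(\Re z-v)-2\cos(\Im z)},\qquad h_*(z)=\Im z.
\]
The ratio $h_v(z)/\Im z$ extends continuously to $\overline S\setminus\{v\}$, and is bounded outside any neighborhood of $v$. Its value at $u\in\R$ is denoted by $K(u,v)$. Thus $K(u,v)=K(u-v)$ for real $v$, and $K(u,*)=1$.

For $z\in S$, let $\P_{z,v}$ be the Doob $h_v$-transform of Brownian motion started at $z$ and killed on $\partial S$. Its limit as $z\to u\in\R\setminus\{v\}$ is the law $\P_{u,v}$ of the excursion from $u$ to $v$, a curve which lies in $S$ except for its endpoints. Put $\mu_{u,v}=K(u,v)\P_{u,v}$. We use the following standard properties; see~\cite[Chapter~5]{Law05}.

\begin{itemize}
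\item[(E1)] \emph{Continuity.} The law $\P_{z,v}$ is weakly continuous in $(z,v)$ for $z\in(S\cup\R)\setminus\{v\}$. As $x\to0$, the diameter of a sample from $\P_{0,x}$ tends to $0$ in probability.

\item[(E2)] \emph{Markov property.} Let $J\subset\overline S$ be closed, with $u\notin J$. Let $\nu_u^J$ be the limit as $\delta\downarrow0$ of $\delta^{-1}$ times the law of Brownian motion from $u+i\delta$ stopped on $J$, restricted to hitting $J$ before $\partial S$. Write $z_\alpha$ for the endpoint of a curve $\alpha$. Under $\mu_{u,v}$ restricted to hitting $J\cap S$, the initial piece $\alpha$ up to the first hit has law $h_v(z_\alpha)\nu_u^J(d\alpha)$. Given $\alpha$, the rest of the curve has law $\P_{z_\alpha,v}$.

\item[(E3)] \emph{Reversal.} For real $v$, the time reversal of $\mu_{u,v}$ is $\mu_{v,u}$. If $J$ and $J'$ are the semicircles bounding two disjoint closed half-disks around $u$ and $v$, then the initial piece $\alpha$ up to $J$ and the reversed final piece $\alpha'$ up to $J'$ have joint law $g_S(z_\alpha,z_{\alpha'})\nu_u^J(d\alpha)\nu_v^{J'}(d\alpha')$. Here $g_S$ is a constant multiple of the Green function of $S$.

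\item[(E4)] \emph{Conformal restriction.} Let $D\subset S$ be a domain that agrees with $S$ near $u$, near $v$ and near the top line. Let $\Phi:D\to S$ be a conformal bijection taking the top line onto itself. Then $\Phi$ maps the restriction of $\mu_{u,v}$ to curves staying in $D$ to the measure $\Phi'(u)\Phi'(v)\mu_{\Phi(u),\Phi(v)}$. Here $\Phi(*)=*$ and $\Phi'(*)=1$.
\end{itemize}

Under $\P_{0,*}$ the real part of the curve is a linear Brownian motion run for an independent time. Its final value $X$ has density $1/(4\cosh^2(x/2))$, by the formula for the Poisson kernel of $S$.

\begin{lemma}\label{lem:fomin}
For real $u<v$, independent samples from $\P_{u,*}$ and $\P_{v,*}$ are disjoint with probability at most $(v-u)/2$.
\end{lemma}
\begin{proof}
Consider simple random walk on $\delta\Z^2$ stopped on $\partial S$, where $\delta=\pi/N$ and $N$ is a large integer. Let $p(\cdot,\cdot)$ be its exit distribution. Let $a$ and $b$ be the sites of height $\delta$ nearest to $u$ and $v$, and let $c$ be to the left of $d$ on the top line. Fomin's identity~\cite{Fom01} (see also~\cite[Section~9.6]{LL10}) states that
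\[
p(a,c)p(b,d)-p(a,d)p(b,c)
\]
is the probability that independent walks from $a$ and $b$ exit at $c$ and $d$ respectively, with the second avoiding the loop erasure of the first.

Condition both walks to exit at the top, and let $Y$ and $Y'$ be the real parts of their endpoints. If the walks are disjoint, then $Y<Y'$ and the second avoids the loop erasure of the first. Summing over $c$ and $d$ shows that this has probability at most $\P[Y<Y']-\P[Y>Y']$.

By Donsker's theorem and the last exit decomposition, the conditioned walks converge to the two excursions as $N\to\infty$. Disjointness is an open condition. So, with $X'$ an independent copy of $X$, the probability in the lemma is at most
\[
\P[X-X'<v-u]-\P[X-X'>v-u]=\P[|X-X'|<v-u].
\]
The density of $X$ is at most $1/4$, which gives the bound.
\end{proof}

\subsection{Curves disjoint from their translates}

\begin{definition}
For $L>0$, a curve $\gamma$ in $\overline S$ is \emph{$L$-good} if $\gamma\cap(\gamma+nL)=\emptyset$ for every integer $n\neq0$. For real $x_0,\dots,x_k$ that are distinct modulo $L$, let $F(L;x_0,\dots,x_k)$ be the mass of $L$-good curves under
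\begin{equation}\label{eq:concat}
\mu_{x_0,x_1}\oplus\dots\oplus\mu_{x_{k-1},x_k}\oplus\mu_{x_k,*}.
\end{equation}
We need three cases:
\[
P(L)=F(L;0),\qquad A(L,x)=F(L;0,x),\qquad M(L,x,y)=F(L;0,x,y)+F(L;0,y,x).
\]
\end{definition}

We omit $L$ from the notation when it is fixed. Note that $0\le A(x)\le K(x)$ and $M(x,y)=M(y,x)$.

\begin{lemma}\label{lem:top}
\emph{(a)} We have $\P[G_\tau]=P(\pi/\tau)$.

\emph{(b)} If an $L$-good curve contains two real points $u<v$, then $v-u<L$.
\end{lemma}
\begin{proof}
(a) The map $\varpi(z)=e^{-2\pi\tau-2i\tau z}$ is a covering of the closed annulus by $\overline S$, with period $L=\pi/\tau$. By conformal invariance and the last exit decomposition, the lift $\gamma$ of $\Gamma=B[\sigma_\tau,T_0]$ is a horizontal translate of a sample from $\P_{0,*}$. Since $\Gamma$ meets each circle at a single point, $G_\tau$ holds exactly when $\Gamma$ does not separate $0$ from $\infty$. By Eilenberg's criterion~\cite[Chapter~IV]{Bur79}, a compact subset of $\C\setminus\{0\}$ has this property exactly when it carries a continuous branch of $\log z$. By uniqueness of path lifting, such a branch exists on $\Gamma$ exactly when $\varpi$ is injective on $\gamma$, that is, when $\gamma$ is $L$-good.

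(b) Otherwise $u<u+L\le v<v+L$. The piece of the curve joining $u$ to $v$ and its translate by $L$ then have interlacing endpoints on the boundary of the upper half-plane, so they meet.
\end{proof}

The next lemma says that a Brownian path which touches one of its translates also crosses it. The argument is standard; a variant appears in~\cite[Appendix~A]{CFSX}.

\begin{lemma}\label{lem:cont}
Let $x_0,\dots,x_k$ be distinct modulo $L$. For almost every $\gamma$ under~\eqref{eq:concat}, the indicator that $\gamma'$ is $L'$-good is constant for $(\gamma',L')$ near $(\gamma,L)$. Consequently $F$ is jointly continuous in all its variables, and
\begin{equation}\label{eq:x-to-0}
\lim_{x\downarrow0}A(L,x)/K(x)=P(L).
\end{equation}
\end{lemma}
\begin{proof}
Goodness is an open condition by compactness, so we only need to treat curves that are not good. For rational $s>0$ and an integer $n\ne0$, let $T$ be the first time after $s$ at which $\gamma$ meets $\gamma[0,s]+nL$. If $\gamma$ is not good, one of these countably many stopping times is finite. Moreover $\gamma(T)\in S$, because the points of $\gamma\cap\partial S$ are distinct modulo $L$.

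Fix a polygonal curve $\beta$ in the open unit disk that starts at $0$, then goes around $0$ and crosses itself transversally. For some $\delta>0$, each curve within distance $2\delta$ of $\beta$ meets every path from $\{|z|\le\delta\}$ to $\S^1$. Just after $T$, the law of $\gamma$ is absolutely continuous with respect to that of Brownian motion. By scaling, the support theorem and Blumenthal's zero-one law, there are a.s.\ arbitrarily small $\rho>0$ for which an initial piece of $\rho^{-1}(\gamma(T+\cdot)-\gamma(T))$ is within $\delta$ of $\beta$. For small $\rho$, the curve $\gamma[0,s]+nL$ joins $\gamma(T)$ to a point at distance more than $2\rho$. Hence the intersection survives all small perturbations of $\gamma$ and $L$.

The remaining assertions follow from (E1) and the continuous mapping theorem.
\end{proof}

\section{A parabolic equation from conformal restriction}\label{sec:pde}

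From now on a dot denotes $\partial_L$ and a prime denotes the derivative in the space variable. Define
\[
\zeta(z)=\zeta(L,z)=\lim_{N\to\infty}\sum_{|n|\le N}\zeta_0(z+nL).
\]
This function is odd, meromorphic and $2\pi i$-periodic, with poles at $L\Z+2\pi i\Z$, and it is smooth in $L$. It satisfies
\begin{equation}\label{eq:zeta}
\zeta(z+L)=\zeta(z)+1,\qquad \zeta'(z)=-\sum_{n\in\Z}K(z+nL),\qquad \zeta(z)=\frac1z+rz+O(z^3),
\end{equation}
where the expansion at $0$ defines $r=r(L)$. Consider the operator
\[
\cD f=\dot f+\tfrac16f''+\zeta f'+(4r-\zeta')f.
\]
This section establishes the following equation.

\begin{theorem}\label{thm:pde}
The function $A^-(L,x)=A(L,x)-A(L,L-x)$ is $C^1$ on $\{0<x<L\}$, is $C^2$ in $x$ for each $L$, and satisfies $\cD A^-=0$.
\end{theorem}

The proof rests on a Ward identity and an error estimate, which we prove in Sections~\ref{sec:ward} and~\ref{sec:arms}.

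\begin{proposition}\label{prop:ward}
The function $A$ is $C^1$ on $\{0<x<L\}$. For distinct $x,y\in(0,L)$, set
\[
\cW_yA(x)=\dot A(x)+\big[\zeta(x-y)+\zeta(y)\big]A'(x)+\big[2\zeta'(x-y)+\zeta'(y)\big]A(x).
\]
Then $\cW_yA(x)=-M(x,y)-M(x,y-L)$.
\end{proposition}

\begin{lemma}\label{lem:arms}
Fix $L$ and a compact set $I\subset(0,L)$. Then $M(x,x+\eps-L)=O(\eps^2)$ as $\eps\downarrow0$, uniformly in $x\in I$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:pde} given Proposition~\ref{prop:ward} and Lemma~\ref{lem:arms}}

\begin{proof}[Proof of Theorem~\ref{thm:pde}]
Fix $L$, and let $y=x+\eps$ with $\eps>0$. By Lemma~\ref{lem:top}(b) we have $M(y,x-L)=0$. The symmetry of $M$ therefore gives
\begin{equation}\label{eq:commute}
\cW_xA(y)-\cW_yA(x)=M(x,y-L)=O(\eps^2),
\end{equation}
locally uniformly in $x$. Since $\zeta$ is odd, the left side is the sum of the three expressions below. We regard them as distributions in $x\in(0,L)$. Taylor's formula for translates holds to any order for distributions, so~\eqref{eq:zeta} yields
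\begin{align*}
\dot A(y)-\dot A(x)&=\eps(\dot A)'+o(\eps),\\
\zeta(\eps)\big[A'(x)+A'(y)\big]+2\zeta'(\eps)\big[A(y)-A(x)\big]&=\eps\big(\tfrac16A'''+4rA'\big)+o(\eps),\\
\zeta(x)A'(y)-\zeta(y)A'(x)+\zeta'(x)A(y)-\zeta'(y)A(x)&=\eps\big(\zeta A''-\zeta''A\big)+o(\eps).
\end{align*}
Now $\zeta A''-\zeta''A=(\zeta A'-\zeta'A)'$. Dividing~\eqref{eq:commute} by $\eps$ and letting $\eps\downarrow0$ thus gives $(\cD A)'=0$. Hence
\[
\cD A=c(L)
\]
for some number $c(L)$. All terms here other than $A''$ are continuous in $x$. So $A$ is $C^2$ in $x$, and the equation holds pointwise.

Let $\check A(L,x)=A(L,L-x)$. By~\eqref{eq:zeta} we have $\zeta(L-x)=1-\zeta(x)$ and $\zeta'(L-x)=\zeta'(x)$. The chain rule gives
\[
\big(\partial_L+\zeta(x)\partial_x\big)\check A(L,x)=\dot A(L,L-x)+\zeta(L-x)A'(L,L-x).
\]
It follows that $\cD\check A(L,x)=(\cD A)(L,L-x)=c(L)$, and so $\cD A^-=0$.
\end{proof}

\subsection{The Ward identity: proof of Proposition~\ref{prop:ward}}\label{sec:ward}

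Fix $L$ and $y\in(0,L)$. Put $y_n=y+nL$ and $H(z)=\sum_{n\in\Z}h_{y_n}(z)=-\Im\zeta(z-y)$. For $t>0$ define
\[
\Phi_t(z)=z+t\zeta(z-y),\qquad S_t=\{z\in S:\Im z>tH(z)\}.
\]
The function $H(z)/\Im z$ is $L$-periodic, is continuous on $\overline S$ away from the points $y_n$, and tends to infinity at each $y_n$. So $S_t$ is obtained from $S$ by removing a neighborhood of each $y_n$, and these neighborhoods shrink to points as $t\downarrow0$. Their shape is chosen to make the uniformizing map explicit. Note that
\begin{equation}\label{eq:period}
\Phi_t(z+L)=\Phi_t(z)+L+t.
\end{equation}

\begin{lemma}\label{lem:map}
The map $\Phi_t$ is a conformal bijection from $S_t$ to $S$, and it takes the top line onto itself.
\end{lemma}
\begin{proof}
We have $\Im\Phi_t(z)=\Im z-tH(z)$, so $0<\Im\Phi_t(z)<\Im z$ on $S_t$. The map is continuous on $\overline{S_t}$, sends $\partial S_t$ into $\partial S$, and tends to infinity at infinity by~\eqref{eq:period}. Hence $\Phi_t:S_t\to S$ is proper, and all points of $S$ have the same number of preimages, counted with multiplicity.

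On the top line $H=0$ and $\Phi_t'>1$, so this line is mapped onto itself. By periodicity, some substrip $\{\pi-\delta<\Im z<\pi\}$ lies in $S_t$ and satisfies $\Re\Phi_t'>0$. Since it is convex, $\Phi_t$ is injective on it. All preimages of a point of this substrip lie in the substrip. So the number of preimages is one.
\end{proof}

\begin{lemma}\label{lem:bump}
Let $u\in\R$ and let $v\neq u$ be a target, neither of them in $y+L\Z$. Let $\mu^t_{u,v}$ be the restriction of $\mu_{u,v}$ to curves that hit $S\setminus S_t$. Then, in the sense of weak convergence of finite measures,
\[
\lim_{t\downarrow0}t^{-1}\mu^t_{u,v}=\sum_{n\in\Z}\mu_{u,y_n}\oplus\mu_{y_n,v}.
\]
\end{lemma}
\begin{proof}
Take $t$ small, and let $J$ be the closure of $S\setminus S_t$. A point $z\in S$ at which a curve from $u$ first hits $J$ satisfies $\Im z=tH(z)$. Therefore
\[
t^{-1}h_v(z)=\sum_{n\in\Z}h_{y_n}(z)\,\frac{h_v(z)}{\Im z}.
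\]
An excursion $\gamma$ from $u$ to $y_n$ must hit $J\cap S$. Let $\gamma^t$ be its initial piece up to the first hit, and let $z_t$ be the endpoint of $\gamma^t$. We apply (E2) with the target $v$ and with each target $y_n$. For a bounded uniformly continuous function $f$ on curves, this gives
\[
t^{-1}\mu^t_{u,v}[f]=\sum_{n\in\Z}\int\mu_{u,y_n}(d\gamma)\,\frac{h_v(z_t)}{\Im z_t}\int f(\gamma^t\oplus\gamma')\,\P_{z_t,v}(d\gamma').
\]
As $t\downarrow0$ we have $\gamma^t\to\gamma$ and $z_t\to y_n$. The ratio $h_v(z_t)/\Im z_t$ is uniformly bounded and tends to $K(y_n,v)$. Since $\sum_nK(u,y_n)<\infty$, the lemma follows from (E1) and dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ward}]
We split the $L$-good curves under $\mu_{0,x}\oplus\mu_{x,*}$ according to whether they hit $S\setminus S_t$.

The mass of curves for which both excursions hit this set is $O(t^2)$ by Lemma~\ref{lem:bump}. Hence, by Lemmas~\ref{lem:bump} and~\ref{lem:cont}, the good curves that hit it have mass $t\sum_nM(x,y_n)+o(t)$. By Lemma~\ref{lem:top}(b), only $n=0$ and $n=-1$ can contribute.

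By~\eqref{eq:period} and Lemma~\ref{lem:map}, for small $t$ a curve that avoids $S\setminus S_t$ is $L$-good exactly when its image under $\Phi_t$ is $(L+t)$-good. Also
\[
\Phi_t(x)-\Phi_t(0)=x+tb,\qquad\text{where } b=b(L,x,y)=\zeta(x-y)+\zeta(y).
\]
Using (E4) and translation invariance, we conclude that
\begin{equation}\label{eq:ward}
\Phi_t'(0)\Phi_t'(x)^2A(L+t,x+tb)=A(L,x)-t\big[M(x,y)+M(x,y-L)\big]+o(t).
\end{equation}
Here $\Phi_t'(0)\Phi_t'(x)^2=1+t[\zeta'(y)+2\zeta'(x-y)]+O(t^2)$. So~\eqref{eq:ward} gives the claimed identity once we know that $A$ is $C^1$.

By~\eqref{eq:ward} and Lemma~\ref{lem:cont}, the continuous function $A$ has a right derivative at $(L,x)$ in the direction $(1,b(L,x,y))$, and this derivative is continuous in $(L,x,y)$. Fix $(L_0,x_0)$. The smooth function $y\mapsto b(L_0,x_0,y)$ is not constant on $(x_0,L_0)$, since it has a pole at $x_0$. So it takes two distinct values $b_1,b_2$ at points where its derivative is nonzero. By the implicit function theorem, each equation $b(L,x,y)=b_j$ has a continuous solution $y$ for $(L,x)$ near $(L_0,x_0)$. Thus $A$ has continuous right derivatives there in the two fixed directions $(1,b_1)$ and $(1,b_2)$. A continuous function of one variable with a continuous right derivative is $C^1$. So these are two-sided derivatives, and $A$ is $C^1$.
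\end{proof}

\subsection{Proof of Lemma~\ref{lem:arms}}\label{sec:arms}

\begin{proof}[Proof of Lemma~\ref{lem:arms}]
Let $\rho=\frac14\min\{1,\operatorname{dist}(I,\{0,L\})\}$, and let $y=x+\eps$ with $\eps<\rho/2$. Let $J$ be the upper semicircle with center $x$ and radius $\rho$. The map $\psi(z)=2\log\frac{\rho+z-x}{\rho-z+x}$ sends the enclosed half-disk onto $S$, and it sends $J$ to the top line. By conformal invariance it sends $\nu_u^J$ to $\pi^{-1}\psi'(u)\P_{\psi(u),*}$. Lemma~\ref{lem:fomin} gives
\begin{equation}\label{eq:two-arms}
\nu_x^J\otimes\nu_y^J\,[\text{the two curves are disjoint}]\le C\eps,
\end{equation}
where $C$ depends only on $\rho$.

In each of the two terms of $M(x,y-L)$, the curve consists of three excursions. Two of their ends are at $x$, and two are at $y-L$. Follow the curve from each of these four ends until it first reaches $J$ or $J-L$, and call the four pieces \emph{arms}. By (E2) and (E3), the joint law of the arms has density $h_0(z_1)g_S(z_2,z_3)h_*(z_4)$ with respect to $(\nu_x^J)^{\otimes2}\otimes(\nu_{y-L}^{J-L})^{\otimes2}$. Here $z_1,\dots,z_4$ are the tips of the arms, in their order along the curve. This density is uniformly bounded, since $J$, $J-L$ and $0$ are at distance at least $\rho$ from one another.

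Translate the two arms at $y-L$ by $L$, and pair each with a different arm at $x$. If the curve is good, the two arms in each pair are disjoint. Under the product measure this event has mass at most $(C\eps)^2$, by~\eqref{eq:two-arms}.
\end{proof}

\section{Proof of Theorem~\ref{thm:product} via the maximum principle}\label{sec:max}

We now identify $A^-$. Define
\[
Q(L,z)=\sum_{n\in\Z}(-1)^nK(z+nL),\qquad \Pi(L)=\prod_{m\ge1}\tanh^2\frac{mL}2.
\]

\begin{proposition}\label{prop:solution}
For $0<x\le L/2$, we have $A^-(L,x)=\Pi(L)Q(L,x)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:product} given Proposition~\ref{prop:solution}]
Divide by $K(x)$ and let $x\downarrow0$. The right side tends to $\Pi(L)$. The left side tends to $P(L)$ by~\eqref{eq:x-to-0}, since $A(L,L-x)\le K(L-x)$ stays bounded. Lemma~\ref{lem:top}(a) now gives~\eqref{eq:product}.
\end{proof}

To prove Proposition~\ref{prop:solution}, we check that $\Pi Q$ solves the equation of Theorem~\ref{thm:pde}, compare the two solutions as $L\to\infty$, and construct a barrier.

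\begin{lemma}\label{lem:explicit}
We have $\cD(\Pi Q)=0$.
\end{lemma}
\begin{proof}
The function $Q$ is even and $2\pi i$-periodic, and $Q(z+L)=-Q(z)$. Differentiating this relation in $L$ gives $\dot Q(z+L)+Q'(z+L)=-\dot Q(z)$. Since $\zeta(z+L)=\zeta(z)+1$, the function $\dot Q+\zeta Q'$ changes sign under $z\mapsto z+L$. Hence so does $\cD Q$.

Write $Q(z)=z^{-2}+s+O(z^2)$ near $0$. Then $\dot Q$ is regular at $0$, and
\[
\cD Q=\frac1{z^4}+\Big(-\frac2{z^4}-\frac{2r}{z^2}\Big)+\Big(\frac1{z^4}+\frac{3r+s}{z^2}\Big)+O(1)=\frac{r+s}{z^2}+O(1).
\]
So $\cD Q-(r+s)Q$ is entire, is $2\pi i$-periodic, and changes sign under $z\mapsto z+L$. It vanishes by Liouville's theorem. Finally, $r+s$ is the value of $Q+\zeta'$ at $0$. By~\eqref{eq:zeta},
\[
-(r+s)=4\sum_{n\ge1\text{ odd}}K(nL)=4\sum_{m\ge1}\frac{me^{-mL}}{1-e^{-2mL}}=\sum_{m\ge1}\frac{2m}{\sinh(mL)}=\frac{\dot\Pi}{\Pi}.
\]
Thus $\cD(\Pi Q)=\dot\Pi Q+(r+s)\Pi Q=0$.
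\end{proof}

\begin{lemma}\label{lem:large}
Let $R=A^--\Pi Q$ and $\theta(L)=\sup_{0<x\le L/2}|R(L,x)|/K(x)$. Then $\theta$ is bounded on $[L_0,\infty)$ for each $L_0>0$, and $\theta(L)\to0$ as $L\to\infty$.
\end{lemma}
\begin{proof}
Let $0<x\le L/2$. We have $Q(x)=\sum_{n\ge0}(-1)^n[K(x+nL)-K(L-x+nL)]$, so~\eqref{eq:K} gives
\[
\big|Q(x)-K(x)+K(L-x)\big|\le\frac{K(x)}{e^L-1}.
\]
Together with $|A^-(x)|\le K(x)$ and $0<\Pi<1$, this proves that $\theta$ is bounded on $[L_0,\infty)$. Since $\Pi(L)\to1$, it remains to show that
\begin{equation}\label{eq:large}
\frac{K(x)-A(x)}{K(x)}\to0\qquad\text{and}\qquad\frac{K(L-x)-A(L-x)}{K(x)}\to0
\end{equation}
as $L\to\infty$, uniformly in $0<x\le L/2$.

We claim that $A(u)/K(u)\to1$ uniformly in $0<u\le2L/3$. A sample from $\P_{0,u}\oplus\P_{u,*}$ is good if it stays in $\{-L/6<\Re z<u+L/6\}$. For the second excursion to leave this region, it must move a horizontal distance $L/6$. The probability of such a move does not depend on $u$ and tends to $0$. For the first excursion, note that $h_u=h_{-u-L/3}$ on the line $\Re z=-L/6$. By (E2), it hits this line with probability $K(u+L/3)/K(u)\le e^{-L/3}$. By symmetry and (E3), the same bound holds for the line $\Re z=u+L/6$. This proves the claim.

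The claim gives the first limit in~\eqref{eq:large}. It also gives the second when $x\ge L/3$, because $K(L-x)\le K(x)$. When $x<L/3$, the second ratio is at most $K(L-x)/K(x)\le e^{-L/3}$.
\end{proof}

\begin{lemma}\label{lem:barrier}
There is a smooth function $V$ on $\{0<x\le L/2\}$ with $V(L,x)\ge K(x)\coth(x/2)$ and $\cD V<0$.
\end{lemma}
\begin{proof}
Let $w=-K'=2\zeta_0K$, so that $w(x)=K(x)\coth(x/2)$. From $\zeta_0^2=K+\frac14$ we get $w'=-(6K+1)K$ and $w''=(12K+1)w$. Hence
\[
\tfrac16w''+\zeta_0w'+\big(\tfrac13+K\big)w=0,\qquad \frac{x|w'|}{w}=\frac{3x}{\sinh x}+x\tanh\frac x2\le3+x.
\]
Put $\xi=\zeta-\zeta_0$. Then $\xi(0)=0$ and $r=\frac1{12}+\xi'(0)$. For $0\le x\le L/2$, \eqref{eq:zeta} gives
\[
0<-\xi'(x)\le m(L):=2\sum_{n\ge1}K\big((n-\tfrac12)L\big),
\]
and so $|\xi(x)|\le x\,m(L)$. Therefore
\[
\cD w=\xi w'+\big(4\xi'(0)-\xi'\big)w<(4+L)\,m(L)\,w.
\]
The function $m$ decays exponentially, so we can take $V(L,x)=w(x)\exp\big(\int_L^\infty(4+\ell)m(\ell)\,d\ell\big)$.
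\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:solution}]
Fix $L_0>0$, and let $\Omega=\{(L,x):L\ge L_0,\ 0<x\le L/2\}$. By Theorem~\ref{thm:pde} and Lemma~\ref{lem:explicit}, we have $\cD R=0$. Both $A^-$ and $Q$ change sign under $x\mapsto L-x$, so $R(L,L/2)=0$. By Lemmas~\ref{lem:large} and~\ref{lem:barrier},
\[
|R|/V\le\theta(L)\tanh(x/2),
\]
which tends to $0$ uniformly on $\Omega$ as $x\to0$ or $L\to\infty$.

Suppose that $\lambda=\sup_\Omega R/V$ is positive. It is then attained at a point $(L_1,x_1)\in\Omega$ with $0<x_1<L_1/2$. The function $Z=R-\lambda V$ is nonpositive on $\Omega$ and vanishes at this point. There we have $Z'=0$ and $Z''\le0$. We also have $\dot Z\le0$, since $(L,x_1)\in\Omega$ for all $L\ge L_1$. Hence $\cD Z(L_1,x_1)\le0$, which contradicts $\cD Z=-\lambda\cD V>0$. So $R\le0$ on $\Omega$. The same argument applies to $-R$, and $L_0$ is arbitrary.
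\end{proof}

\section{Consequences of the product formula}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $|q|<1$ and $z\ne0$, the quintuple product identity (see e.g.~\cite[(1.1)]{Cha05}) reads
\begin{multline*}
\sum_{k\in\Z}q^{3k^2-2k}\big(z^{3k}-z^{2-3k}\big)\\
=(1-z^2)\prod_{n\ge1}(1-q^{2n})(1-zq^{2n-1})(1-z^{-1}q^{2n-1})(1-z^2q^{4n})(1-z^{-2}q^{4n}).
\end{multline*}
Dividing by $1-z^2$ and letting $z\to-1$ gives the classical formula
\[
\sum_{k\in\Z}(-1)^{k-1}(3k-1)q^{3k^2-2k}=\prod_{n\ge1}\frac{(1-q^{2n})^5}{(1-q^n)^2}.
\]
Take $q=e^{-2\pi\tau}$ and multiply by $\frac{\sqrt3}2q^{1/3}$. As $k$ ranges over $\Z$, the number $n=|3k-1|$ ranges once over the positive integers not divisible by $3$. We obtain
\[
\sum_{n\ge1}(-1)^{n-1}n\sin\Big(\frac{2\pi}3n\Big)\exp\Big(-\frac{2\pi}3n^2\tau\Big)=\frac{\sqrt3}2\,\frac{\eta(2i\tau)^5}{\eta(i\tau)^2}.
\]
By the transformation rule $\eta(i/s)=\sqrt s\,\eta(is)$, the right side of~\eqref{eq:exact} therefore equals
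\[
4\tau\frac{\eta(2i\tau)^4}{\eta(i\tau)^2}=\frac{\eta\big(\frac i{2\tau}\big)^4}{\eta\big(\frac i\tau\big)^2}=\prod_{n\ge1}\frac{(1-e^{-\pi n/\tau})^4}{(1-e^{-2\pi n/\tau})^2}=\prod_{n\ge1}\tanh^2\Big(\frac{\pi n}{2\tau}\Big).
\]
This is $\P[G_\tau]$ by Theorem~\ref{thm:product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsw}]
Clearly $E_\tau\subset G_\tau$. For a lower bound, note that $B[T_\tau,T_0]$ avoids $e^{-2\pi(\tau+1)}\S^1$ with probability $1/(\tau+1)$. Conditioned on this, it has the law of the part of $B[\sigma_{\tau+1},T_0]$ after the first visit to $e^{-2\pi\tau}\S^1$, by (E2) and rotation invariance. On $G_{\tau+1}$, that part does not separate $0$ from $\infty$. Hence
\[
\frac{\P[G_{\tau+1}]}{\tau+1}\le\P[E_\tau]\le\P[G_\tau].
\]
By~\eqref{eq:exact} we have $\P[G_\tau]\sim4\tau e^{-\pi\tau/2}$ as $\tau\to\infty$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:winding}]
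Let $L=\pi/\tau$ and $q=e^{-L}$. The event in the corollary says that the real part of a sample from $\P_{0,*}$ stays in $(-L,L)$. Its final value satisfies $\P[X>x]=1/(1+e^x)$. By the reflection principle, the event has probability
\[
1-4\sum_{k\ge0}(-1)^k\,\P[X>(2k+1)L]=1-4\sum_{k\ge0}\frac{(-1)^kq^{2k+1}}{1+q^{2k+1}}.
\]
By Jacobi's two-square theorem, this equals $\big(\sum_{n\in\Z}(-q)^{n^2}\big)^2$. Gauss's identity $\sum_{n\in\Z}(-q)^{n^2}=\prod_{n\ge1}\frac{1-q^n}{1+q^n}$ turns it into the product~\eqref{eq:product}.
\end{proof}

\end{document}
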